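\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\cX}{\mathcal X}
\newcommand{\cN}{\mathcal N}
\newcommand{\ep}{\varepsilon}
\newcommand{\pf}{\noindent{\it Proof}\ \ }
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}
\title{The Sampling Complexity of Multistage Stochastic Programming}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Sampling methods for a general stochastic program with $T$ stages use of order
$\ep^{-2(T-1)}$ scenarios to find an $\ep$-optimal first decision. Since the work of
Shapiro and Nemirovski, the growth of this exponent has been regarded as the basic
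obstacle in multistage optimization.

We determine the number of samples that the problem itself requires. For fixed $T$ and
decisions in $\R^d$ it is $d^{T-1}\ep^{-2}$, up to logarithmic factors. The upper bound
is attained by a multilevel method which telescopes in every stage. It needs no
convexity, no smoothness and no independence between stages. For convex programs a
second method returns an $\ep$-optimal decision in
$\ep^{-2}(dT\log(1/\ep))^{O(T)}$ operations.

The matching lower bound holds for all algorithms and already for linear programs. It
also shows that exponential growth in $T$ is unavoidable at a fixed accuracy, and that
no method with a dimension-free guarantee can improve on the exponent $2(T-1)$.
\end{abstract}

\section{Introduction}\label{sec:I}

Sequential decision problems with exogenous uncertainty lead to the recursion
\begin{equation}\label{eq:bell}
\begin{split}
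V_t(x',\xi_t)&=\inf_{x\in X_t(x',\xi_t)}\big\{f_t(x',x,\xi_t)+Q_t(x,\xi_t)\big\},\\
Q_t(x,\xi_t)&=\E\big[V_{t+1}(x,\xi_{t+1})\,\big|\,\xi_t\big],\qquad Q_T=0 .
\end{split}
\end{equation}
Here $x\in\R^d$ is the decision at stage $t=1,\dots,T$, and $x'$ is the preceding
decision. The variable $\xi_t$ is the history of the data up to stage $t$. Its law is
accessible only through a simulator which extends a given history by one step. The
task is to find a first decision which is within $\ep$ of optimal.

The usual method replaces each conditional expectation by a sample average. This
requires of order $\ep^{-2}$ branches at each node of a scenario tree, and so of order
$\ep^{-2(T-1)}$ scenarios. Shapiro and Nemirovski \cite{SN05,S06} derived this estimate,
and argued from it that multistage programs are intractable even at moderate accuracy.
Reaiche \cite{R16} showed that the growth is real for this particular method. To our
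knowledge it has remained open whether the exponent belongs to the method or to the
problem. We answer this question, with upper and lower bounds that agree in both $d$
and $\ep$.

Two bodies of work set the context. In stochastic programming, the algorithms of Swamy
and Shmoys \cite{SS12} and of Lan and Zhou \cite{LZ21} apply to dependent data, but
their exponents of $1/\ep$ grow with $T$. The latter, for instance, uses
$O(\ep^{-4})$ scenarios for three stages. Bounds for dual dynamic programming
\cite{L22} require independent stages and are exponential in $d$. In simulation,
multilevel Monte Carlo \cite{H01,G08} attains rates close to $\ep^{-2}$ for optimal
stopping \cite{ZWBG} and for repeatedly nested expectations \cite{SW23}. It has
polynomial cost for Bellman equations with finitely many actions \cite{BJKK}, and for
optimizing a single decision through a nest of expectations \cite{SHK}. These are the
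closest precedents for our upper bounds, and recursive use of the multilevel method is
taken from them. In these works each nest applies a given function to a fixed finite
number of conditional expectations. In \eqref{eq:bell} each nest optimizes over a
continuum, and the cost must not be polynomial in the size of a grid of decisions. We
know of no earlier lower bound, valid for all algorithms, of the order obtained here.

Our starting point is the analysis of Bayesian inversion by Hoang, Schwab and Stuart
\cite{HSS}. They telescope simultaneously in two approximations, that of the posterior
and that of the integrand. They keep the pairs of levels with $l+l'\le l_{\max}$ and
give each pair $4^{\,l_{\max}-l-l'}$ samples. As a result the costs of sampling and of
approximation no longer multiply. We use this allocation with one index for each stage
of \eqref{eq:bell}.

\subsection{Overview of Paper}

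An estimate of $Q_t$ has two errors: the fluctuation of the average over $\xi_{t+1}$,
and the error in each value of $V_{t+1}$ that enters the average. Suppose that
$V_{t+1}$ can be estimated to accuracy $2^{-k}$ at cost $A4^k$. A plain average of
accuracy $2^{-l}$ needs $4^l$ terms of cost $A4^l$ each, so the exponent increases at
every stage. The difference of the estimates at levels $k$ and $k-1$, however, has size
$2^{-k}$ and needs only $4^{l-k}$ samples. Each level then costs about $A4^l$. The
hypothesis on $V_{t+1}$ is thereby reproduced for $Q_t$, with a larger $A$ and the same
exponent.

We develop this calculation in three ways. First, we carry it out for whole functions
of the decision, in the maximum norm. One set of scenarios then serves all decisions,
and $A$ grows by a factor of about $d$ per stage. Second, we make it computationally
efficient for convex programs. Multilevel estimates have negative weights and are not
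convex, so we combine them with a cutting plane method that tolerates inexact values.
Third, we show that a factor $d$ per stage is necessary, by building a linear program
whose solution recovers a secret shared among the leaves of the scenario tree. The table
gives the results for fixed $T$, with logarithms omitted.

\begin{center}\small
\begin{tabular}{|l|c|c|c|c|}\hline
 & Nested averages & Multilevel & Multilevel cutting plane & Any method\\ \hline
Assumption \ref{ass} & (i) & (i) & (i), (ii) & (i), (ii)\\ \hline
Draws & $d^{T-1}\ep^{-2(T-1)}$ & $d^{T-1}\ep^{-2}$ & $d^{O(T)}\ep^{-2}$ & $\Omega(d^{T-1}\ep^{-2})$\\ \hline
Operations & -- & -- & $d^{O(T)}\ep^{-2}$ & $\Omega(d^{T-1}\ep^{-2})$\\ \hline
\end{tabular}
\end{center}

Section \ref{sec:P} states the problem and collects the approximation tools. The last
three columns of the table are Theorems \ref{thm:up}, \ref{thm:cvx} and \ref{thm:low},
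proved in Sections \ref{sec:M}, \ref{sec:C} and \ref{sec:L}. Section \ref{sec:Z}
concludes. Appendices A, B and C prove three auxiliary statements of a known type, on
averages in the maximum norm, inexact convex minimization and linear codes.

\subsection{Overview of Notation}

We write $\|\cdot\|$ for the maximum norm and $|\cdot|$ for the Euclidean norm. The
letter $C$ denotes absolute constants, and $k$ and $l$ denote accuracy levels.
Throughout, $T\ge2$, $d\ge1$, $L\ge1$, $0<\ep\le1/2$, and
\[
\Lambda=T+\log(L/\ep).
\]
We take all functions, including the infima in \eqref{eq:bell} and the selections of
near-minimizers, to be measurable.

\section{Multistage Problem and Approximations}\label{sec:P}

\subsection{The Problem}

The initial history $\xi_1$ is deterministic and $\cX_0=\{x_0\}$. For $1\le t\le T$ we
are given sets $\cX_t\subset[-1,1]^d$, real costs $f_t$, and nonempty feasible sets
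$X_t(x',\xi_t)\subset\cX_t$ for all $x'\in\cX_{t-1}$. The space of histories is arbitrary.

\begin{assumption}\label{ass}
For all $t$, $x'\in\cX_{t-1}$ and $\xi_t$:
\begin{enumerate}
\item[(i)] $|V_t(x',\xi_t)|\le1$, and $Q_t(\cdot,\xi_t)$ is $L$-Lipschitz on $\cX_t$
with respect to $\|\cdot\|$;
\item[(ii)] $\cX_t$ is compact and convex and contains a Euclidean ball of radius $1/L$;
$X_t(x',\xi_t)$ is closed and convex; $Q_t(\cdot,\xi_t)$ and $f_t(x',\cdot,\xi_t)$ are
convex on $\cX_t$, and the latter is $L$-Lipschitz with respect to $\|\cdot\|$.
\end{enumerate}
\end{assumption}

Part (i) fixes the scale of the costs, and permits integer decisions and nonconvex
costs. The convexity of $Q_t$ in part (ii) holds if the costs are jointly convex in the
decisions and the constraints have convex graphs.

An algorithm knows the costs and constraints, but not the law of the data. A
\emph{draw} is one independent sample of $\xi_{t+1}$ given a history $\xi_t$ chosen by
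the algorithm. The \emph{regret} of $x\in X_1(x_0,\xi_1)$ is
\[
\mathcal R(x)=f_1(x_0,x,\xi_1)+Q_1(x,\xi_1)-V_1(x_0,\xi_1).
\]
An \emph{$\ep$-solution} is a random feasible $\hat x$ with
$\E\,\mathcal R(\hat x)\le\ep$.

\subsection{Quantization of the Decisions}

Fix $\eta>0$ and divide $[-1,1]^d$ into $K=\lceil2/\eta\rceil^d$ cubes of side at most
$\eta$. Choose a point of $\cX_t$ in each cube that meets $\cX_t$. This gives a set
$\cN_t$ of at most $K$ points, and a map $\pi_t:\cX_t\to\cN_t$ with
$\|x-\pi_tx\|\le\eta$. For $g\in\R^{\cN_t}$ and $x'\in\cN_{t-1}$ let
\[
\Phi_t(g,\xi_t)(x')={\rm clip}\Big(\inf_{x\in X_t(x',\xi_t)}
\{f_t(x',x,\xi_t)+g(\pi_tx)\}\Big),
\]
where clip is the projection onto $[-1,1]$. The quantized problem is
\[
\bar Q_T=0,\qquad \bar V_t(\xi_t)=\Phi_t(\bar Q_t(\xi_t),\xi_t),\qquad
\bar Q_{t-1}(\xi_{t-1})=\E[\bar V_t(\xi_t)\,|\,\xi_{t-1}] .
\]

\begin{proposition}\label{prop:net}
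Let Assumption \ref{ass}(i) hold. Then
$\|\Phi_t(g,\xi_t)-\Phi_t(g',\xi_t)\|\le\|g-g'\|$, and
$|\bar Q_1(\xi_1)(\pi_1x)-Q_1(x,\xi_1)|\le TL\eta$ for all $x\in\cX_1$.
\end{proposition}
\pf Neither the infimum nor clipping increases uniform distances, which gives the first
claim. Let $e_t$ be the supremum of $|\bar Q_t-Q_t|$ over $\cN_t$ and over histories.
Then $|\bar Q_t(\xi_t)(\pi_tx)-Q_t(x,\xi_t)|\le e_t+L\eta$ on $\cX_t$. Since
$|V_t|\le1$, the same bound holds for $|\bar V_t-V_t|$ on $\cN_{t-1}$. Hence
$e_{t-1}\le e_t+L\eta$. As $e_T=0$, we obtain $e_1+L\eta\le TL\eta$. \qed

\subsection{Plain Nested Averages}

The following is a form of Nemirovski's inequality \cite{DGVW}. It is proved in
Appendix A.

\begin{proposition}\label{prop:nem}
Let $\Gamma=\lceil16\log(2K)\rceil$. For independent, square integrable random vectors
$Z_i$ with at most $K$ coordinates,
\[
\E\Big\|\sum_i(Z_i-\E Z_i)\Big\|^2\le\Gamma\sum_i\E\|Z_i\|^2 .
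\]
\end{proposition}

Suppose that each expectation in the quantized problem is replaced by an average over
$M$ draws. Each stage then adds at most $(\Gamma/M)^{1/2}$ to the root mean square
error. Taking $M$ of order $\Gamma T^2\ep^{-2}$ gives $M^{T-1}$ scenarios. This is the
classical estimate in the first column of the table.

\subsection{Convex Minimization from Inexact Values}

We need a minimization method whose error is \emph{linear} in the error of the function
values. Methods of this kind go back to Nemirovski and Yudin \cite{NY83}; see also
\cite{AFHKR,BLNR}. Appendix B proves the following deterministic version.

\begin{proposition}\label{prop:cut}
Let $\cX\subset[-1,1]^d$ be compact and convex, and contain a Euclidean ball of radius
$1/L$. Let $\phi:\cX\to\R$ be continuous and convex, with $\max\phi-\min\phi\le G$ and
$G\ge1$. Suppose that an oracle returns values of $\phi$ with error at most
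$\delta\le1$, and let $\ell\ge1+\log(3GL\sqrt d/\delta)$. There is an algorithm which
makes at most $C_0(d\ell)^6$ oracle calls and returns a queried point $\hat x\in\cX$ with
\[
\phi(\hat x)\le\min\phi+C_0(d\ell)^5\delta .
\]
Here $C_0\ge1$ is an absolute integer constant. The number of arithmetic operations and
of projections onto $\cX$ is polynomial in $d\ell$.
\end{proposition}

\section{Multilevel Sampling}\label{sec:M}

In this section we count only draws, and impose only Assumption \ref{ass}(i). The main
result is Theorem \ref{thm:up}.

\subsection{Derivation of the Estimator}

Consider a single expectation $\E V(\xi)$, where $V$ takes values in $[-1,1]^K$ and
$\xi$ can be drawn at unit cost. Let $V^k(\xi)$, $k\ge1$, be randomized estimators of
$V(\xi)$, and put $V^0=0$. The identity $V^{l+1}=\sum_{k=1}^{l+1}(V^k-V^{k-1})$ suggests
the estimator
\begin{equation}\label{eq:ML}
E^l=\sum_{k=1}^{l+1}\frac1{M_{lk}}\sum_{i=1}^{M_{lk}}
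\big(V^k(\xi^{k,i})-V^{k-1}(\xi^{k,i})\big),\qquad
M_{lk}=9\Gamma(l+1)4^{\,l+1-k}.
\end{equation}
The $\xi^{k,i}$ are independent draws, and every call of an estimator uses fresh
randomness. The two terms in a difference share only $\xi^{k,i}$.

For the quantized problem we define estimators backwards in $t$. We set
$\hat Q_T^l=0$ and $\hat V_t^0=0$. For $l\ge1$ we set
\begin{equation}\label{eq:rec}
\hat V^l_t(\xi_t)=\Phi_t\big(\hat Q^l_t(\xi_t),\xi_t\big).
\end{equation}
For $t<T$, $\hat Q_t^l(\xi_t)$ is the estimator \eqref{eq:ML} with
$V^k=\hat V^k_{t+1}$ and with draws conditional on $\xi_t$. Along any branch of the
resulting tree the powers of $4$ in the sample sizes telescope. This is the counterpart,
with one index per stage, of the allocation in \cite{HSS}.

\subsection{Error and Complexity Analysis}

\begin{proposition}\label{prop:ML}
Suppose that, for $1\le k\le l+1$ and every $\xi$, the estimator $V^k(\xi)$ costs at
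most $A4^k$ and satisfies $\E[\|V^k(\xi)-V(\xi)\|^2\,|\,\xi]\le4^{-k}$. Then
\[
\E\|E^l-\E V(\xi)\|^2\le4^{-l},
\]
and the draws and calls in \eqref{eq:ML} cost at most $9\Gamma(l+1)^2(1+5A)4^l$.
\end{proposition}
\pf The error hypothesis also holds for $k=0$, since $\|V\|\le1$. The mean of $E^l$ is
$\E V^{l+1}(\xi)$, so its bias has norm at most $2^{-l-1}$. The triangle inequality gives
\[
\E\|V^k(\xi)-V^{k-1}(\xi)\|^2\le(2^{-k}+2^{1-k})^2=9\cdot4^{-k}.
\]
Apply Proposition \ref{prop:nem} to all the summands of \eqref{eq:ML} at once. Then
\[
\E\|E^l-\E E^l\|^2\le\Gamma\sum_{k=1}^{l+1}\frac{9\cdot4^{-k}}{M_{lk}}=4^{-l-1}.
\]
Adding bias and fluctuation in $L^2$ proves the error bound. The cost is at most
\[
\sum_{k=1}^{l+1}M_{lk}\big(1+A4^k+A4^{k-1}\big)
=9\Gamma(l+1)4^l\sum_{k=1}^{l+1}\big(4^{1-k}+5A\big),
\]
which gives the second claim. \qed

\begin{theorem}\label{thm:up}
Under Assumption \ref{ass}(i), an $\ep$-solution can be found with at most
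\[
(Cd\Lambda^3)^{T-1}\,\ep^{-2}
\]
draws.
\end{theorem}
\pf Take $\eta=\ep/(8TL)$ and $l_0=\lceil\log_2(4/\ep)\rceil$. Then
$\Gamma\le Cd\Lambda$. By backward induction, using Propositions \ref{prop:net} and
\ref{prop:ML}, for every history and every $l\ge1$,
\[
\E\|\hat Q_t^l-\bar Q_t\|^2\le4^{-l},\qquad\E\|\hat V_t^l-\bar V_t\|^2\le4^{-l}.
\]
Compute $\hat Q=\hat Q_1^{l_0}(\xi_1)$. Let $\hat x$ minimize
$f_1(x_0,x,\xi_1)+\hat Q(\pi_1x)$ over $X_1(x_0,\xi_1)$ to within $\ep/4$.
By Proposition \ref{prop:net},
\[
\E\,\mathcal R(\hat x)\le2\big(2^{-l_0}+TL\eta\big)+\ep/4\le\ep .
\]

The levels used at stage $t$ are at most $l_0+t-1$. Thus $l+1\le l_*:=l_0+T\le C\Lambda$
in every application of \eqref{eq:ML}. Define $A_T=0$ and
$A_t=9\Gamma l_*^2(1+5A_{t+1})$. By Proposition \ref{prop:ML}, a call at stage $t$ and
level $l$ makes at most $A_t4^l$ draws. Since
$1+A_t\le46\Gamma l_*^2(1+A_{t+1})$ and $4^{l_0}\le64\ep^{-2}$, the total is at most
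$64(46\Gamma l_*^2)^{T-1}\ep^{-2}$. \qed

\begin{remark}\rm
The method also yields a policy. At each stage, restart it from the current decision
and history with tolerance $\ep/T$. By \eqref{eq:bell}, the excess expected cost of the
policy is the sum of the expected regrets at the stages, and so is at most $\ep$.
\end{remark}

\section{Multilevel Cutting Plane Method}\label{sec:C}

The vectors in \eqref{eq:rec} have length exponential in $d$. For convex programs we
avoid them by estimating $Q_t$ only at the points requested by the algorithm of
Proposition \ref{prop:cut}. An \emph{operation} is a draw, an evaluation of some $f_t$,
a Euclidean projection onto some $\cX_t$ or $X_t(x',\xi_t)$, or an elementary operation
on real numbers.

\subsection{Derivation of the Estimator}

Let Assumption \ref{ass}(i),(ii) hold. Fix $t$, $x'$ and $\xi_t$, write
$X=X_t(x',\xi_t)$, and define on $\cX_t$ the convex function
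\[
\phi(x)=f_t(x',x,\xi_t)+Q_t(x,\xi_t)+2L\,{\rm dist}(x,X),
\]
with the Euclidean distance. The first two terms together are $2L$-Lipschitz. Projection
onto $X$ therefore does not increase $\phi$, and $\min\phi=V_t(x',\xi_t)$. The
oscillation of $\phi$ is at most $G=8L\sqrt d$.

For a sufficiently large absolute constant $C_1$, put
\begin{gather*}
\ell=C_1d\Lambda^2,\qquad n=\lceil C_0(d\ell)^6\rceil,\qquad\kappa=C_0(d\ell)^5+1,\qquad
b=\lceil\log_2(4\kappa)\rceil,\\
k_0=\lceil\log_2(1/\ep)\rceil,\qquad k_*=k_0+T(b+1).
\end{gather*}
Since $T\le\Lambda$, we have
$k_*\le C\Lambda\log(C_1d^2\Lambda^2)\le Cd\Lambda^2(\log C_1+4)$. Hence $C_1$ can be
fixed so that
\begin{equation}\label{eq:ell}
\ell\ge1+\log(3GL\sqrt d)+k_* .
\end{equation}
Let $J$ be the least odd integer with $ne^{-J/8}\le4^{-k_*}/(8L)$. Then $J\le C\ell$.

We define scalar estimators $\tilde V_t^k(x',\xi_t)$, with $\tilde V^0_t=0$. For
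$1\le k\le k_0+(t-1)(b+1)$, run the algorithm of Proposition \ref{prop:cut} on $\phi$
with $\delta=2^{-k-1}/\kappa$. This is permitted by \eqref{eq:ell}, because
$\delta\ge2^{-k_*}$.

To answer a query at $x$, compute $f_t$ and the distance exactly. If $t=T$, use
$Q_T=0$. Otherwise replace $Q_t(x,\xi_t)$ by the median of $J$ independent copies of
\eqref{eq:ML}, with $K=1$, level $l=k+b$, and the estimators $\tilde V_{t+1}^j(x,\cdot)$
for $j\le l+1$. These levels are in the range allowed at stage $t+1$.

The output $\tilde V_t^k$ is the oracle value at $\hat x$, clipped to $[-1,1]$. If
inaccurate answers cause the algorithm to exceed its bounds on calls or operations, or
to meet an undefined step, we stop it and return $0$ and any point of $\cX_t$.

\subsection{Error and Complexity Analysis}

\begin{proposition}\label{prop:cvx}
In every call with $k\ge1$, with probability at least $1-4^{-k}/(8L)$,
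\begin{equation}\label{eq:good}
\phi(\hat x)-\min\phi\le2^{-k-1}\quad\hbox{and}\quad|\tilde V_t^k-V_t|\le2^{-k-1}.
\end{equation}
Consequently $\E|\tilde V_t^k-V_t|^2\le4^{-k}$.
\end{proposition}
\pf We use backward induction on $t$. At $t=T$ the oracle is exact. For $t<T$,
Proposition \ref{prop:ML} shows that each copy of \eqref{eq:ML} has root mean square
error at most $2^{-k-b}\le\delta/2$. Its error therefore exceeds $\delta$ with
probability at most $1/4$. By Hoeffding's inequality, the error of the median exceeds
$\delta$ with probability at most $e^{-J/8}$. This holds conditionally on the earlier
queries, since the randomness is fresh.

Thus all answers are accurate, except with probability $ne^{-J/8}\le4^{-k}/(8L)$. When
they are, Proposition \ref{prop:cut} bounds both quantities in \eqref{eq:good} by
$\kappa\delta=2^{-k-1}$. The error of $\tilde V^k_t$ never exceeds $2$. Its mean square
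is therefore at most $4^{-k}/4+4^{-k}/2$. \qed

\begin{theorem}\label{thm:cvx}
Under Assumption \ref{ass}(i),(ii), an $\ep$-solution can be computed with at most
$(d\Lambda)^{CT}\ep^{-2}$ operations.
\end{theorem}
\pf Run the procedure at $t=1$ with $k=k_0$, and project $\hat x$ onto $X_1(x_0,\xi_1)$.
On the event \eqref{eq:good} the regret is at most $2^{-k_0-1}\le\ep/2$. It is always at
most $4L$. The expected regret is therefore at most $\ep/2+4^{-k_0}/2\le\ep$.

Let $A_t4^k$ bound the work of a call at stage $t$ and level $k$, and put $A_{T+1}=0$.
By Proposition \ref{prop:ML}, the oracle answers in such a call cost at most
\[
CnJk_*^2(1+A_{t+1})4^{k+b},
\]
apart from work polynomial in $d\ell$. The numbers $n$, $J$, $k_*$, $\ell$ and $4^b$ are
bounded by fixed powers of $d\Lambda$, and $d\Lambda\ge2$. We may therefore take
$A_t=(d\Lambda)^C(1+A_{t+1})$. Since $4^{k_0}\le4\ep^{-2}$, the claim follows. \qed

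\section{Lower Bounds}\label{sec:L}

We now show that the factor $d^{T-1}$ in Theorem \ref{thm:up} cannot be avoided. Each
node of a scenario tree will hold a hidden symbol, which is distributed among its
children by a secret sharing scheme \cite{Sh79,M93}. A convex stage cost makes the value
function of the node depend on that symbol. Maxima of linear functions indexed by a
code were used by Feldman \cite{F16} for a different lower bound in stochastic convex
optimization.

\subsection{Construction of the Problems}

Let $d\ge176T^3$ and $\ep\le1/24$. Let $q$ be the power of two in $[11T^2,22T^2)$, and put
\[
r=\Big\lfloor\frac d{176T^3}\Big\rfloor,\qquad m=8rT,\qquad\gamma=1-\frac1T,\qquad
B=\Big\lfloor\frac1{576\,\ep^2}\Big\rfloor .
\]
Then $r,B\ge1$ and $mq\le d$. The following is proved in Appendix C by the usual random
coding argument.

\begin{proposition}\label{prop:code}
There are nonempty sets $\mathcal C_\sigma\subset\F_q^m$, $\sigma\in\F_q$, such that:
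\begin{enumerate}
\item[(a)] any $r$ coordinates of a uniform element of $\mathcal C_\sigma$ are
independent and uniform on $\F_q$;
\item[(b)] if $\sigma\ne\sigma'$, any $w\in\mathcal C_\sigma$ and
$w'\in\mathcal C_{\sigma'}$ differ in at least $\gamma m$ coordinates.
\end{enumerate}
\end{proposition}

{\it The tree.} The root, at stage $1$, has $mB$ children $(i,j)$, with $i\le m$ and
$j\le B$. Every node at a stage $2,\dots,T-1$ has $m$ children, numbered by $i\le m$.
Thus each node $v$ other than the root has an index $i(v)\in\{1,\dots,m\}$. The data
process moves from a node to a uniformly chosen child.

{\it The symbols.} Each node $v$ other than the root has a symbol $s(v)\in\F_q$. At stage
$2$ the symbols are independent and uniform on $\{0,1\}\subset\F_q$. Given $s(v)$ for a
node $v$ which is not a leaf, choose $w(v)$ uniformly from $\mathcal C_{s(v)}$,
independently of the other choices. Give the $i$th child of $v$ the symbol $w_i(v)$.

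The symbols are chosen once and then fixed, and each outcome defines one problem. For
$t<T$ the history $\xi_t$ is just the current node. The history $\xi_T$ is the leaf
together with its symbol.

{\it The costs.} Let $\cX_t=X_t=[0,1]^d$. Label $mq$ of the coordinates as
$x_{i,\sigma}$, with $i\le m$ and $\sigma\in\F_q$, and ignore the others. For
$w\in\F_q^m$ write $w[x]=m^{-1}\sum_ix_{i,w_i}$. Define
\begin{align*}
f_1(x_0,x,\xi_1)&=-\frac{\gamma^{T-2}}{2m}\sum_{i=1}^m(x_{i,0}+x_{i,1}),\\
f_t(x',x,v)&=\gamma^{T-t-1}\max_{\sigma\in\F_q}\ \max_{w'\in\mathcal C_\sigma}
\big\{\gamma x'_{i(v),\sigma}-w'[x]\big\},\qquad2\le t\le T-1,\\
f_T(x',x,(v,\sigma))&=x'_{i(v),\sigma}.
\end{align*}
These functions are the same for all the problems. They are jointly convex and piecewise
linear, so each problem is a multistage linear program.

\begin{proposition}\label{prop:val}
For a node $v$ at stage $t\ge2$ we have $V_t(x',v)=\gamma^{T-t}x'_{i(v),s(v)}$. The
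first-stage objective is
\begin{equation}\label{eq:obj}
f_1+Q_1=\frac{\gamma^{T-2}}{2m}\sum_{i=1}^m\bar\zeta_i\,y_i,\qquad
y_i=x_{i,1}-x_{i,0},\qquad\bar\zeta_i=\frac1B\sum_{j=1}^B\zeta_{ij},
\end{equation}
where $\zeta_{ij}=1$ if $s(i,j)=1$ and $\zeta_{ij}=-1$ otherwise. Assumption
\ref{ass}(i),(ii) holds with $L=2$.
\end{proposition}
\pf The formula for $V_T$ is immediate. Let $2\le t<T$, assume the formula at stage
$t+1$, and write $w=w(v)$, $s=s(v)$, $i=i(v)$. Averaging over the children gives
$Q_t(x,v)=\gamma^{T-t-1}w[x]$. The choice $(\sigma,w')=(s,w)$ in the maximum shows that
$f_t+Q_t\ge\gamma^{T-t}x'_{i,s}$ for every $x$.

For equality, take $x_{j,w_j}=0$ for all $j$ and set the other coordinates to $1$. Then
$w[x]=0$, and $w'[x]$ is the fraction of coordinates in which $w'$ differs from $w$.
Terms of the maximum with $\sigma=s$ are at most $\gamma x'_{i,s}$. By Proposition
\ref{prop:code}(b), terms with $\sigma\ne s$ are at most
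$\gamma-\gamma=0\le\gamma x'_{i,s}$. This proves the formula for $V_t$.

Equation \eqref{eq:obj} follows by averaging
$x_{i,s(i,j)}=\frac12(x_{i,0}+x_{i,1})+\frac12\zeta_{ij}y_i$. Finally, $|V_t|\le1$; the
functions $f_t$ and $Q_t$ are convex and $1$-Lipschitz in $x$; and $[0,1]^d$ contains a
ball of radius $1/2$. \qed

\subsection{Information Analysis}

Let $S$ be a set of leaves. We say that $S$ \emph{opens} a leaf if the leaf belongs to
$S$. It opens any other node at a stage $t\ge2$ if it opens at least $r+1$ children of
that node. To open a node at stage $2$, $S$ must contain at least $(r+1)^{T-2}$ leaves
of its subtree.

\begin{proposition}\label{prop:hide}
If a fixed set $S$ does not open $v$, then the symbols of the leaves of $S$ in the
subtree of $v$ are jointly independent of $s(v)$.
\end{proposition}
\pf We show that their conditional law given $s(v)=\sigma$ does not depend on $\sigma$.
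For a leaf there is nothing to prove. Otherwise, given $w(v)$, the subtrees of the
children are independent, and the law of the $i$th subtree depends only on $w_i(v)$. By
induction, the law of the symbols on $S$ in the subtree of an unopened child does not
depend on $w_i(v)$ either. The joint law thus depends on $w(v)$ only through the
coordinates of the opened children. There are at most $r$ of these. By Proposition
\ref{prop:code}(a), they have the same law for every $\sigma$. \qed

\begin{theorem}\label{thm:low}
Let $d\ge176T^3$ and $\ep\le1/24$. Suppose that an algorithm, possibly randomized and
adaptive, returns an $\ep$-solution for each of the linear programs above. Then for at
least one of them its expected number of draws is at least
\[
\frac1{1728}\Big(\frac d{176T^3}\Big)^{T-1}\ep^{-2}.
\]
\end{theorem}
\pf Choose the problem at random as described. The internal randomness of the algorithm
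and the simulator's choices of children are independent of the symbols. Condition on
both. The algorithm then becomes a deterministic adaptive rule for reading symbols of
leaves, and each draw reads at most one.

Let $\mathcal F_p$ be generated by the first $p$ distinct readings, and let it be constant
after the algorithm stops. There are finitely many leaves. Each atom of $\mathcal F_p$ is
an event of the form ``the leaves of a given set $S$ carry given symbols''. Put
$\mu_{ij}^p=\E[\zeta_{ij}\,|\,\mathcal F_p]$. The subtrees of the stage $2$ nodes are
independent, so $\mu^p_{ij}$ depends only on the readings in the subtree of $(i,j)$.
Hence at most one of the martingales $\mu_{ij}$ moves at each step. By Proposition
\ref{prop:hide}, $\mu^p_{ij}=0$ while $(i,j)$ is unopened.

Write $\mu_{ij}$ also for the terminal value, and let $\nu_i$ be the final number of
opened nodes $(i,j)$. Orthogonality of martingale increments gives
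\[
\E\Big(\sum_j\mu_{ij}\Big)^2=\sum_p\sum_j\E(\mu^{p+1}_{ij}-\mu^p_{ij})^2
=\sum_j\E\mu_{ij}^2\le\E\nu_i .
\]
The output is a function of the readings and satisfies $|y_i|\le1$. Therefore
$\E[\bar\zeta_iy_i]\ge-(\E\nu_i)^{1/2}/B$. By Jensen's inequality this remains true when
the conditioning is removed.

The sum $Z=\sum_j\zeta_{ij}$ has $\E Z^2=B$ and $\E Z^4\le3B^2$. H\"older's inequality
gives $\E|Z|\ge(B/3)^{1/2}$. The minimum of \eqref{eq:obj} is attained at
$y_i=-{\rm sign}\,\bar\zeta_i$. With $\nu=\sum_i\nu_i$, it follows that
\[
\frac1{24\sqrt B}\ \ge\ \ep\ \ge\ \E\,\mathcal R(\hat x)\ \ge\
\frac{\gamma^{T-2}}2\Big(\frac1{\sqrt{3B}}-\frac{(\E\nu/m)^{1/2}}B\Big).
\]
Since $\gamma^{T-2}/2\ge1/(2e)>1/6$, this forces
$\E\nu\ge(3^{-1/2}-1/4)^2mB\ge mB/12$.

The number of draws is at least $(r+1)^{T-2}\nu$. We also have $m\ge8(r+1)$,
$B\ge1/(1152\ep^2)$ and $r+1\ge d/(176T^3)$. The claimed bound therefore holds on average
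over the problems, and so for one of them. \qed

\begin{corollary}\label{cor}
(a) For $d=352T^3$ and $\ep=1/24$, every algorithm needs at least $2^{T-1}/3$ expected
draws on some linear program satisfying Assumption \ref{ass} with $L=2$.

(b) Consider programs of arbitrary dimension in which the decisions range over fixed
convex subsets of the Euclidean unit ball, and the costs are jointly convex and
$1$-Lipschitz in the Euclidean norm. For fixed $T$ and small $\ep$, every algorithm needs
at least $c_T\,\ep^{-2(T-1)}$ expected draws on some such program, where $c_T>0$.
\end{corollary}
\pf Part (a) is a special case of Theorem \ref{thm:low}. For (b), take
$d=\lfloor(48\ep)^{-2}\rfloor$, which is at least $176T^3$ for small $\ep$. Use the
problems constructed for accuracy $1/24$. Their costs are jointly $2$-Lipschitz in the
Euclidean norm. Dividing the decisions by $\sqrt d$ and the costs by $2\sqrt d$ puts them
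in the stated class. An $\ep$-solution of a rescaled problem has expected regret at most
$2\sqrt d\,\ep\le1/24$ in the original one. It therefore needs
$\frac13(d/(176T^3))^{T-1}$ expected draws on some problem. \qed

\section{Conclusions}\label{sec:Z}

Let $N$ be the least worst-case expected number of draws needed for an $\ep$-solution
under Assumption \ref{ass}(i). For $L\ge2$, $d\ge176T^3$ and $\ep\le1/24$, Theorems
\ref{thm:up} and \ref{thm:low} give
\[
\frac1{1728}\Big(\frac d{176T^3}\Big)^{T-1}\ep^{-2}\ \le\ N\ \le\
(Cd\Lambda^3)^{T-1}\ep^{-2}.
\]
The same bounds hold for convex programs and for linear programs. In particular:
\begin{itemize}
\item the exponent of $1/\ep$ is $2$ for every number of stages, and for convex programs
this also holds for the number of operations;
\item the exponent of $d$ is $T-1$, and the intractability in the horizon predicted in
\cite{SN05} holds for all algorithms;
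\item the exponent $2(T-1)$ cannot be improved by a dimension-free method, so the bound
$\ep^{-4}$ for three stages has the best possible order among such methods.
\end{itemize}

Some questions remain. We have not determined the correct powers of $T$ and
$\log(1/\ep)$ per stage. The exponent of $d$ in Theorem \ref{thm:cvx} is larger than
$T-1$ by a constant factor, which we have not tried to optimize. The linear programs in
Section \ref{sec:L} have exponentially many constraints per stage, and we do not know
whether the same lower bound holds with polynomially many.

\section*{Appendix A: Averages in the Maximum Norm}

{\it Proof of Proposition \ref{prop:nem}}\ \ Let $\epsilon_i$ be independent uniform
signs. By symmetrization, the left side is at most $4\E\|\sum_i\epsilon_iZ_i\|^2$.
Condition on the $Z_i$ and put $\varsigma^2=\sum_i\|Z_i\|^2$, which we may take to be
positive. Each coordinate $S_j$ of $\sum_i\epsilon_iZ_i$ satisfies
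$\E e^{\lambda S_j}\le e^{\lambda^2\varsigma^2/2}$ for all real $\lambda$. Integrating
this against a centred Gaussian $\lambda$ of variance $1/(2\varsigma^2)$ gives
$\E\exp(S_j^2/(4\varsigma^2))\le\sqrt2$. By Jensen's inequality,
$\E\max_jS_j^2\le4\varsigma^2\log(\sqrt2K)$. Averaging over the $Z_i$ completes the
proof. \qed

\section*{Appendix B: Cutting Planes from Inexact Values}

{\it Proof of Proposition \ref{prop:cut}}\ \ We use the ellipsoid method with shallow
cuts, starting from the ball of radius $\sqrt d$ about the origin. In each round we work
in affine coordinates in which the current ellipsoid is the unit ball. Oracle answers
$\hat\phi$ are stored and reused.

{\it Shallow cuts.} Every point with $|y|\le1$ and $y_1\le1/(4d)$ satisfies
\[
|y|^2+d^{-1}(y_1+1)\big(y_1-1/(4d)\big)\le1 .
\]
Completing the square shows that this inequality defines an ellipsoid whose volume,
relative to the unit ball, is at most
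\[
\big(1+1/(2d^2)\big)^{d/2}(1+1/d)^{-1/2}
\le\exp\Big(\frac1{4d}-\frac{\log2}{2d}\Big)\le e^{-1/(11d)}.
\]
After a rotation, this applies to any cut $\langle g,y-z\rangle\le0$ with $g\ne0$ and
$|z|\le1/(4d)$. All points queried below have norm at most $1/(4d)$. If one of them lies
outside $\cX$, its projection supplies such a cut which retains all of $\cX$. We then
make that cut and end the round.

{\it A round.} Put
\[
a=\frac1{8d\sqrt\ell},\qquad\varrho=\frac a{40\sqrt d\,\ell},\qquad h=\varrho a,\qquad
\tau=\frac{3\delta}{\varrho^2},\qquad u(z)=\hat\phi(z)-\hat\phi(0).
\]
Query $0$ and the points $\pm ae_i$. Suppose first that $u(\pm ae_i)\le\tau$ for all $i$
and both signs. In this case we stop the algorithm. For $y\in\cX$ with $|y|\le1$, the
point $-ay/\sqrt d$ lies in the convex hull of the $\pm ae_i$. Convexity along the line
through $y$ and $0$ then gives
\begin{equation}\label{eq:flat}
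\phi(0)\le\phi(y)+(\tau+2\delta)\sqrt d/a .
\end{equation}

Otherwise, start from a point $z=\pm ae_i$ with $u(z)>\tau$, and consider
\[
H(z)=u(z)\exp(-|z|^2/a^2).
\]
Query the neighbours $z\pm he_i$. Move to one of them if this multiplies $H$ by more than
$e^{\varrho^2}$, and repeat until no move is possible. Initially $H>\tau/e$, and always
$u\le3G\le\tau e^{\ell-1}$. There are therefore at most $\ell/\varrho^2$ moves, and each
visited point satisfies
\[
|z|\le a\sqrt\ell=1/(8d),\qquad u(z)>\tau/e>\delta/\varrho^2 .
\]
Its neighbours have norm at most $1/(4d)$, as required.

At the final point,
$u(z\pm he_i)\le u(z)\exp(2\varrho^2\pm2\varrho z_i/a)$. Using
$\cosh x\le e^{x^2/2}$ and $4\varrho^2\ell\le1$, we find
\[
D_i:=u(z+he_i)+u(z-he_i)-2u(z)\le2u(z)\big(e^{4\varrho^2\ell}-1\big)
\le16\varrho^2\ell\,u(z).
\]
Put $\hat g_i=(u(z+he_i)-u(z-he_i))/(2h)$. All the neighbours lie in $\cX$, so $z$ is an
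interior point and $\phi$ has a subgradient $g$ there. Each $g_i$ lies between the
backward and forward difference quotients of $\phi$. Hence
\[
|g_i-\hat g_i|\le\frac{D_i/2+2\delta}h\le\frac{10\varrho\ell\,u(z)}a=\frac{u(z)}{4\sqrt d}.
\]
For $y\in\cX$ with $|y|\le1$ we have $\sum_i|y_i-z_i|\le2\sqrt d$. Moreover
$\phi(z)\ge\phi(0)+u(z)-2\delta>\phi(0)+u(z)/2$. Therefore
\begin{equation}\label{eq:cutok}
\phi(y)\ge\phi(z)+\langle\hat g,y-z\rangle-u(z)/2>\phi(0)+\langle\hat g,y-z\rangle .
\end{equation}
Taking $y=0$ shows that $\hat g\ne0$. We make the cut $\langle\hat g,y-z\rangle\le0$ and
end the round.

{\it Termination.} Run at most $\lceil11d^2\ell\rceil$ rounds, and return the queried
point of $\cX$ with the smallest oracle value. Let $x^*$ minimize $\phi$, and let
$Y=x^*+(\delta/G)(\cX-x^*)$. On $Y$ we have $\phi\le\min\phi+\delta$, and $Y$ contains a
ball of radius $\delta/(GL)$. By the volume estimate and the choice of $\ell$, the
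ellipsoid cannot contain $Y$ after all the rounds.

There are thus two possibilities. The algorithm may stop while $x^*$ is still in the
ellipsoid, in which case \eqref{eq:flat} applies with $y=x^*$. Or a cut removes a point
of $Y$, in which case \eqref{eq:cutok} shows that the centre in that round has
$\phi<\min\phi+\delta$. Choosing the best oracle value loses at most a further $2\delta$.
The total error is $O(d^{9/2}\ell^{7/2}\delta)$. Each round makes
$O(d\ell/\varrho^2)=O(d^4\ell^4)$ queries, for a total of $O(d^6\ell^5)$. \qed

\section*{Appendix C: Existence of the Codes}

{\it Proof of Proposition \ref{prop:code}}\ \ Choose $g_0,\dots,g_{3r}$ independently and
uniformly from $\F_q^m$, and let
$\mathcal C_\sigma=\sigma g_0+{\rm span}(g_1,\dots,g_{3r})$.

Property (a) holds if every $r$ columns of the matrix with rows $g_1,\dots,g_{3r}$ are
linearly independent. The number of nonzero vectors with at most $r$ nonzero entries is
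at most
\[
\binom mr q^r\le(8eTq)^r\le q^{2r},
\]
since $8eT\le11T^2\le q$. Each lies in the kernel of the matrix with probability
$q^{-3r}$. So (a) fails with probability at most $q^{-r}$.

The difference of elements of $\mathcal C_\sigma$ and $\mathcal C_{\sigma'}$, with
$\sigma\ne\sigma'$, is a nonzero multiple of one of the $q^{3r}$ vectors
$g_0+\sum_{j\ge1}c_jg_j$. Each of these is uniform on $\F_q^m$. It has at least $8r=m/T$
zero entries with probability at most
\[
\binom m{8r}q^{-8r}\le(eT/q)^{8r}\le q^{-4r},
\]
since $(eT)^2\le q$. So (b) also fails with probability at most $q^{-r}$. As
$2q^{-r}<1$, some choice satisfies both properties. \qed

\end{document}
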